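# Toric degenerations without walls: a short proof and a correction of the Gross–Siebert theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the existence theorem for toric degenerations without wall structures, scattering diagrams or Hodge theory. The proof uses a cohomology vanishing on toric strata and a residue identity. The theorem cannot be proved exactly as printed, because it is false in dimension four, and we give a counterexample. Our corrected statement drops one of the printed hypotheses and adds another, which is automatic in dimension at most three and for simple tropical manifolds.

## 1. Results

Let $\Bbbk$ be algebraically closed of characteristic zero. Let $(X,D)$ be a positive, pre-polarized toric log CY-pair of dimension $n$ with proper components, in the sense of [GS11, §1.2]. Its intersection complex $(B,\mathscr P,\varphi)$ may be non-compact or non-orientable, and may have boundary.

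The letters $\sigma,\rho,\tau$ denote cells of codimension $0,1,2$. A cell is *interior* if it is not contained in $\partial B$. A cell $\omega$ gives a toric stratum $X_\omega$ with open torus $T_\omega$. The log structure is singular along $Z=\bigcup Z_\rho$, where $\rho$ runs over interior cells and $Z_\rho\subset X_\rho$ is a Cartier divisor.

For a cell $\tau$, let $Z_1,\dots,Z_l$ be the distinct non-empty divisors among the $Z_\rho\cap X_\tau$ with $\rho\supset\tau$. Let $R_i$ be the set of $\rho$ giving $Z_i$. Let $f_i$ be a Laurent equation of $Z_i$, with Newton polytope $\Xi_i$. Consider these conditions.

* **(i)** Every lattice point of $\Xi_i$ is a vertex.
* **(ii)** Each $Z_i$ is reduced and irreducible, and $|R_i|\le3$.
* **(iii)** If functions $a_i$ on the vertices of $\Xi_i$ satisfy $\sum a_i(m_i)=0$ for every vertex $\sum m_i$ of $\sum\Xi_i$, then each $a_i$ is constant (Minkowski transversality).
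* **(iv)** No irreducible component of any $Z_i\setminus T_\tau$ lies on $Z_\rho$ for five or more $\rho\supset\tau$.

Gross and Siebert call $X$ *locally rigid* if (i)–(iii) hold for all $\tau$. Their main theorem [GS11, Theorem 1.30] asserts that $(X,D)$, with its log structure, then arises from a *formal toric degeneration*. This is a flat normal formal deformation $\hat X$ over $\Bbbk[[t]]$, with a reduced divisor $\hat D$ lifting $D$, which is log smooth outside a closed subset of $X$ of codimension two containing no stratum.

**Theorem A.** *If (i), (ii) and (iv) hold for every interior $\tau$, then $(X,D)$ arises from a formal toric degeneration.*

**Theorem B.** *There is a proper, locally rigid, positive, pre-polarized toric log CY-pair of dimension four that does not arise from a formal toric degeneration.*

So some additional hypothesis is unavoidable, while (iii) is not needed in Theorem A. Condition (iv) costs nothing in the following cases.

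* For $n\le3$ it is empty, since $Z_i\subset T_\tau$.
* If $(B,\mathscr P)$ is simple, then (i) and (ii) hold and $\sum|R_i|\le4$ [GS11, Remark 1.29]. So Theorem A gives the reconstruction theorem [GS11, Theorem 0.1] in all dimensions.

We use (iv) only in Lemma 5.2. The proof of [GS11, Proposition 3.23(2)] takes the conclusion of that lemma for granted. Our proof therefore applies to every locally rigid pair for which that step is valid.

**Previous proofs.** The proof in [GS11] extends the two-dimensional construction of Kontsevich and Soibelman [KS]. It builds a wall structure by scattering at three kinds of joints, followed by homological corrections.

The other known route is the logarithmic Bogomolov–Tian–Todorov theorem of Chan–Leung–Ma [CLM] and Felten–Filip–Ruddat [FFR], which builds on [GS10]; see also [F]. It allows non-toric components, but assumes that $X$ is proper with toroidal log singularities. (See [FZ] for the non-toroidal case.) It needs Hodge–de Rham degeneration and the Batalin–Vilkovisky formalism.

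**This proof.** Local lifts from one order to the next form a torsor under an explicit sheaf (§3). A slightly larger sheaf has no $H^1$, so a global lift exists up to one rational "defect" on each $X_\tau$ (§4). Residues show that the defects vanish (§5). We do not recover the tropical description of the family given in [GS11].

Several ingredients are borrowed. The monoid $\tilde P$ of §3 comes from [GS10] and [GS11, §4.4], and the normalization in §4 from [GS11, §3.6]. Constant terms and divergence-free vector fields come from [KS], and working with the codimension one pieces follows [GHS]. Lemma 5.1 is related to the period computation of [RS]. The counterexample is suggested by Altmann's two smoothings of the cone over the sextic del Pezzo surface [A].

## 2. Preliminaries

### The data

We recall the set-up of [GS11, §1.2]. Write $\Lambda_\omega$, $\eta_\omega$, $K_\omega$ for the character lattice, generic point and function field of $X_\omega$. Write $p_v$ for the point given by a vertex $v$.

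Choose $v\in\omega$, and let $\Lambda$ be the lattice of the fan at $v$. The tangent cones along $\omega$ form a fan $\Sigma_\omega$ in $\Lambda_{\mathbb R}$ with convex support, on which $\varphi$ is strictly convex. Put
$$P_\omega=\{(m,a)\in\Lambda\oplus\mathbb Z: m\in|\Sigma_\omega|,\ a\ge\varphi(m)\},\qquad t=z^{(0,1)}.$$
Then $V(\omega)=\bigcup_{\omega'\supseteq\omega}T_{\omega'}$ equals $\operatorname{Spec}\Bbbk[P_\omega]/(t)$. Near a point of $T_\omega\setminus Z$ the log structure is pulled back from the toric one by a *chart*. This is an étale map $z^m\mapsto h_mz^m$ with $h_m$ invertible.

Let $\rho=\sigma^+\cap\sigma^-$ be interior, with primitive normal $d_\rho$ positive on $\sigma^+$. Then $V(\rho)=T_\rho\times\{xy=0\}$, where $x=z^m$, $y=z^{-m}$ and $\langle d_\rho,m\rangle=1$. Along $T_\rho\setminus Z$ the log structure is that of $xy=t^\kappa f_\rho$ with $\kappa\ge1$; that is, it has the chart $(x,y/f_\rho)$.

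The *slab function* $f_\rho$ is regular on $X_\rho\cap V(v)$ and defines $Z_\rho$ there. After rescaling monomials, $f_\rho(p_v)=1$. Changing $v$ multiplies $y$ and $f_\rho$ by the same monomial.

Slab functions determine the log structure. A system of invertible functions comes locally from a chart if and only if
$$\prod_{\rho\supset\tau}(f_\rho|_{X_\tau})^{\langle d_\rho,m\rangle}=1\quad\text{for all $m$ and all interior }\tau \tag{1}$$
[GS06, Theorem 3.22]. Here and below, the cells around $\tau$ are co-oriented cyclically.

Under (ii), taking orders along $Z_i$ in (1) gives $\sum_{\rho\in R_i}d_\rho=0$. So $|R_i|$ is $2$ or $3$, and this is the only linear relation among these $d_\rho$. Moreover, the $f_\rho$ with $\rho\in R_i$ agree on $X_\tau$, since they have the same divisor and the same value at $p_v$.

### Standard tools

Put $A_k=\Bbbk[t]/(t^{k+1})$.

**(T1)** Toric varieties are Cohen–Macaulay. On a complete one, globally generated line bundles have no higher cohomology [CLS, §9.2].

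An effective Cartier divisor avoiding the fixed points is globally generated, because its base locus is torus-invariant. If $f$ is its Laurent equation, its sections are the $g/f$ with $g$ supported in the Newton polytope of $f$. Each fixed point $p_v$ selects a vertex $m(v)$ of that polytope, and every vertex occurs. The value of $g/f$ at $p_v$ is the ratio of the coefficients of $z^{m(v)}$.

**(T2)** If $\mathcal F$ is maximal Cohen–Macaulay and $S$ is closed of codimension at least $c$, then $\mathcal H^i_S(\mathcal F)=0$ for $i<c$ [H, §3]. So removing $S$ does not change $H^i(\mathcal F)$ for $i\le c-2$.

**(T3)** An affine log smooth deformation over $A_{k-1}$ lifts to $A_k$, uniquely up to isomorphism. The automorphisms of a lift are the relative log derivations of the central fibre [K, 3.14].

We also use the exact sequence, with sums over interior cells,
$$0\to\mathcal O_X\to\bigoplus\mathcal O_{X_\sigma}\to\bigoplus\mathcal O_{X_\rho}\to\bigoplus\mathcal O_{X_\tau}\to\cdots. \tag{2}$$
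It is exact because on $V(v)$, in weight $m$, it computes the Borel–Moore homology of the interior of the tangent cone of $|\Sigma_v|$ at $m$. Using all cells resolves the ideal $\mathcal I_D$ in the same way. Hence $\mathcal O_X$ and $\mathcal I_D$ are maximal Cohen–Macaulay.

Let $Z'$ and $Z''$ be the intersections of $Z$ with the union of the strata of codimension two and three, respectively. Since $Z$ contains no stratum, they have codimension at least $3$ and $4$ in $X$. We work on $U=X\setminus Z''$. Until §7 we assume the hypotheses of Theorem A.

### The sheaf $\mathcal Q$

Let $\Theta$ be the locally free sheaf of relative log derivations on $X\setminus Z$. Let $\Theta(\omega)$ be its fibre at $\eta_\omega$, which contains $\Lambda_\omega^\perp$ canonically. Off $Z$, the restriction $\Theta|_{X_\sigma}$ is the toric log tangent sheaf $\Theta_\sigma=\mathcal O_{X_\sigma}\otimes\Lambda_\sigma^*$. We write $\partial_\nu z^m=\langle\nu,m\rangle z^m$.

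In the coordinates at a vertex of an interior $\rho$, a field $\xi\in\mathcal O\otimes\Lambda^*$ gives two elements $\xi^\pm\in\Theta(\rho)$, one from each side. Evaluating them on the chart $(x,y/f_\rho)$ shows that
$$\xi^--\xi^+=\frac{\xi(f_\rho)}{f_\rho}\,d_\rho. \tag{3}$$
So the following subsheaf of $\Theta(\rho)$ is the same for both signs:
$$E_\rho=\Theta_{\sigma^\pm}|_{X_\rho}+\mathcal O_{X_\rho}(Z_\rho)\,d_\rho\ \cong\ \mathcal O_{X_\rho}^{\,n-1}\oplus\mathcal O_{X_\rho}(Z_\rho).$$
Put $\mathcal E=\bigoplus E_\rho$. We have a complex
$$\bigoplus\Theta_\sigma\xrightarrow{\ \delta\ }\mathcal E\xrightarrow{\ \partial\ }\bigoplus_{\tau\text{ interior}}\Theta(\tau),\qquad(\delta\xi)_\rho=\xi_{\sigma^+}-\xi_{\sigma^-},\quad(\partial e)_\tau=\sum_{\rho\supset\tau}e_\rho(\eta_\tau).$$
Let $\mathcal D_\sigma\supset\Theta_\sigma$ be the direct image of the tangent sheaf of $T_\sigma$, and put $\mathcal D=\bigoplus\mathcal D_\sigma$. Define
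$$\mathcal Q'=(\mathcal D\oplus\mathcal E)\big/\{(\xi,-\delta\xi):\xi\in\textstyle\bigoplus\Theta_\sigma\}.$$
Extend $\partial$ to $\mathcal Q'$ by zero on $\mathcal D$, and let $\mathcal Q$ be its kernel.

**Lemma 2.1.**

1. *Off $Z$ we have $\mathcal Q=\mathcal D/\Theta$. On each $V(\rho)$ we have $\mathcal Q=\mathcal Q'$.*
2. *Sections of $\mathcal Q$ are determined by their germs at the points $\eta_\rho$, and they extend across $Z'$.*
3. *$H^1(U,\mathcal Q')=0$.*

*Proof.* For the first part, tensor (2) with $\Theta$, and note that $V(\rho)$ meets no $X_\tau$. For the others use
$$0\to\mathcal E\to\mathcal Q'\to\bigoplus\mathcal D_\sigma/\Theta_\sigma\to0.$$
Sections of the outer terms are determined at the $\eta_\rho$. By (T2), $\mathcal H^i_{Z'}(E_\rho)$ and $\mathcal H^i_{Z'}(\mathcal D_\sigma/\Theta_\sigma)=\mathcal H^{i+1}_{Z'}(\Theta_\sigma)$ vanish for $i\le1$. So sections of $\mathcal Q'$ extend across $Z'$. The condition $\partial=0$ is checked at the points $\eta_\tau$, which lie outside $Z$.

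Finally, $H^1(U,\mathcal D_\sigma)=0$ since $T_\sigma$ is affine, and $H^1(U,E_\rho)=H^2(U,\Theta_\sigma)=0$ by (T1) and (T2). All sums are locally finite, so $H^1(U,\mathcal Q')=0$. ∎

Let $\omega$ have codimension one or two. If $\omega$ is an interior $\tau$, its *blocks* are the sets $R_i$. Otherwise its blocks, also written $R_i$, are the singletons $\{\rho\}$ with $\rho\supseteq\omega$ interior. Put $b_i=(f_\rho^{-1}d_\rho)_{\rho\in R_i}\in\mathcal E$. Then $\partial b_i=0$.

**Lemma 2.2.** *For $p\in T_\omega$, the module $\mathcal Q_p$ is generated by $\mathcal D_p$ and the $b_i$.*

*Proof.* Let $e\in\mathcal E_p$ satisfy $\partial e=0$. We reduce $e$ to zero modulo $\operatorname{im}\delta$ and the $b_i$. Number the interior cells $\rho_1,\dots,\rho_r$ in order around $\omega$, and let $\sigma_j$ be the maximal cell following $\rho_j$. Subtracting elements of $\delta\Theta_{\sigma_1},\delta\Theta_{\sigma_2},\dots$ in turn makes $e_j=g_jf_{\rho_j}^{-1}d_{\rho_j}$ with $g_j$ regular. Unless $\omega$ is an interior $\tau$, this works for all $j$ and finishes the proof.

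For interior $\tau$ it works for $j<r$. The monomial defining $X_\tau$ in $X_{\rho_j}$ vanishes on the other $X_{\rho_{j'}}$. Multiplying our generators by these monomials gives every element of $\mathcal E_p$ that vanishes along $X_\tau$. So we may restrict everything to $X_\tau$.

Now $\sum e_j=0$ shows that $e_r\in g_rf_{\rho_r}^{-1}d_{\rho_r}+\mathcal O\otimes\Lambda_\tau^\perp$ for some regular $g_r$. It also shows that $\sum_{\rho_j\in R_i}g_jd_{\rho_j}$ vanishes on $Z_i$. Hence $g_j|_{Z_i}$ is the same for all $\rho_j\in R_i$. After subtracting multiples of the $b_i$, all $e_j$ lie in $\mathcal O\otimes\Lambda_\tau^\perp$. This module lies in every $\Theta_{\sigma_j}|_{X_\tau}$, so a second pass makes $e_1,\dots,e_{r-1}$ zero. Then $e_r=0$ too. ∎

## 3. Local lifts form a torsor

### Presentations

Let $p\in Z\cap U$, so that $p\in T_\omega$ with $\omega$ of codimension one or two. For each block choose a convex integral piecewise linear function $\psi_i$ on $\Sigma_\omega$ with kink $1$ along the $\rho\in R_i$ and no other kinks. For interior $\tau$ this is possible because $\sum_{R_i}d_\rho=0$. Put
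$$\tilde P=\{(m,a,c)\in P_\omega\times\mathbb Z^l: c_i\ge\psi_i(m)\}.$$
The ring $\Bbbk[\tilde P]$ is free over $\Bbbk[t,w_1,\dots,w_l]$ on the monomials $z^m=z^{(m,\varphi(m),\psi(m))}$. Its reduction modulo $t$ defines $V(\omega)\times\mathbb A^l$.

Let $\mathcal W$ be a flat lift over $A_k$ of an affine neighbourhood $W$ of $p$. A *presentation* of $\mathcal W$ is a $\Bbbk[t]$-algebra map $\alpha:\Bbbk[\tilde P]\to\mathcal O(\mathcal W)$ with two properties:

* $F_i=\alpha(w_i)$ restricts to $f_\rho$ on $X_\rho$ for $\rho\in R_i$.
* Modulo $t$, the $\alpha(z^m)$ form a chart $h$ whose slab functions are $1$ on the blocks and $f_\rho$ on the other cells.

If $\omega=\rho$ we take $h=\mathrm{id}$. A presentation then consists of lifts of the coordinates of $T_\rho$ and a triple $(x,y,F)$ with $xy=t^\kappa F$. A presentation at a point of $T_\tau$ gives such triples at nearby points of $Z\cap T_\rho$, after multiplication by units.

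Presentations exist for $k=0$. Indeed, the $f_\rho$ in a block agree on $X_\tau$ and so have a common extension $F_i$. The remaining $f_\rho$ equal $1$ on $X_\tau$, so $h$ exists by (1).

A presentation defines a log smooth deformation off $Z$. At a point of $W\setminus Z$ and for each $i$, either $F_i$ is a unit or $\psi_i$ is linear on the star of the corresponding cell. Choose $X_\sigma$ through the point, and let $\psi_\sigma$ be the linear extension of $\psi|_\sigma$. Then $(m,a)\mapsto\alpha(z^{(m,a,\psi_\sigma(m))})$ is a chart there, independent of $\sigma$ up to units. Modulo $t$ its slab functions are the $f_\rho$, and it is log smooth by flatness. For a triple it is the chart $(x,y/F)$.

Presentations lift to higher order. The étale map $h\times\mathrm{id}:W\times\mathbb A^l\to V(\omega)\times\mathbb A^l$ lifts uniquely to étale schemes $Y_k$ over $\Bbbk[\tilde P]/(t^{k+1})$. A presentation embeds $\mathcal W$ in $Y_k$ as the zero scheme of lifts of the regular sequence $w_i-F_i|_W$. Lift these equations to $Y_{k+1}$.

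### Framed deformations

A *framed deformation of order $k$* of an open set $W\subset U$ consists of the following.

* A flat lift of $W$ over $A_k$.
* A log smooth lift of the log structure on $W\setminus Z$, which near each point of $W\cap Z$ comes from a presentation.
* A *framing*, meaning a trivialization of the deformation over each $W\cap T_\sigma$.

The tori are schematically dense, so framed deformations have no non-trivial automorphisms and form a sheaf. By (T2) they are determined by their restriction to $W\setminus Z$.

Fix one of order $k-1$, and let $\mathcal L$ be its sheaf of lifts to order $k$. We have just seen that $\mathcal L$ is locally non-empty. A section $\xi$ of $\mathcal D$ acts on $\mathcal L$ by *reframing*: the expression $g$ of a function in the framing becomes $g+t^k\xi(g)$. By (T3), this makes $\mathcal L$ a torsor under $\mathcal D/\Theta=\mathcal Q$ off $Z$.

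The $w_i$ enter the products $z^mz^{m'}$ only together with a factor $t$. So we may change $F_i$ in order $k$ and keep the rest of a presentation. The effect on the lift is:
$$\text{replacing $F_i$ by $F_i+t^kg$ subtracts $g\,b_i$.} \tag{4}$$
It suffices to check this at $\eta_\rho$ for $\rho\in R_i$, since the charts at the other $\eta_\rho$ do not change. There the chart $(x,\bar y)$, with $\bar y=y/F$, becomes $(x,\bar y(1-t^kg/F))$. This is the effect of reframing by the field $\xi$ equal to $0$ on $\sigma^+$ and to $-(g/F)\bar y\,\partial/\partial\bar y$ on $\sigma^-$. We have $\delta\xi=-(g/f_\rho)d_\rho$, which proves (4).

**Lemma 3.1.** *Near $p\in Z\cap T_\rho$, two triples presenting the same log deformation are related by a sequence of the moves*
$$(x,y,F)\ \mapsto\ (ux,u'y,uu'F),\quad(x+t^\kappa a,\,y,\,F+ay),\quad(x,\,y+t^\kappa a,\,F+ax),$$
*where $u,u'\equiv1$ modulo $t$.*

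*Proof.* The moves change the chart $(x,y/F)$ only by units. Suppose the triples agree modulo $t^j$, with differences $t^j(a,b,g)$. We make them agree modulo $t^{j+1}$.

If $j\ge1$, comparing their equations gives $ay+bx=0$ on $X$. So $a\in(x)$ and $b\in(y)$ modulo $t$, and the first move arranges $a\equiv b\equiv0$ modulo $t$. The log structures agree, so (4) in order $j$ gives $g|_{X_\rho}=0$. For $j=0$ both conclusions hold by definition. Thus $g\in(x,y,t)$, and the last two moves remove $g$ modulo $t$. ∎

**Proposition 3.2.** *The action off $Z$ extends to make $\mathcal L$ a $\mathcal Q$-torsor.*

*Proof.* By Lemma 2.2 and (4), adding a local section of $\mathcal Q$ to a lift gives a lift. It remains to show that the difference of two lifts, a section of $\mathcal Q$ off $Z$, extends across $Z$. By Lemma 2.1 it suffices to do so at a point $p\in Z\cap T_\rho$.

Moves lift to order $k$. So by Lemma 3.1 we may choose presentations of the two lifts that agree in order $k-1$. The lifts are then hypersurfaces $xy=t^\kappa F$ and $xy=t^\kappa(F+t^kg)$ in an open subset of $T_\rho\times\mathbb A^2_{A_k}$. These are the same scheme. By (4), the lifts differ by a reframing and a regular multiple of $f_\rho^{-1}d_\rho$. ∎

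## 4. A global lift up to defects

A *pre-lift* is a section over $U$ of the $\mathcal Q'$-torsor induced by $\mathcal L$. Pre-lifts exist by Lemma 2.1, and on each $V(\rho)$ they are lifts. Locally a pre-lift has the form
$$s=s'+e,\qquad s'\in\mathcal L,\quad e\in\mathcal E. \tag{5}$$
Its *defects* $o_\tau=(\partial e)_\tau\in\Theta(\tau)$ do not depend on this decomposition. A pre-lift with zero defects is a lift.

We will use (5) near points $p\notin Z$ as follows. For $X_\rho\ni p$, extend $e_\rho$ to a field $\xi^\rho\in\Theta_{\sigma^+,p}$. Put $\xi^\rho=0$ if $\rho\subset\partial B$. Then on $V(\rho)$ near $p$, the lift $s$ is $s'$ reframed by $\xi^\rho$.

**Constant terms.** Let $\omega'$ be a face of $\omega$, and let $g\in K_\omega$ be a monomial times a function regular at $\eta_{\omega'}$. Then $g$ has a Laurent expansion along $X_{\omega'}$, graded by $\Lambda_\omega/\Lambda_{\omega'}$. Let $c_{\omega'}(g)\in K_{\omega'}$ be its term of weight zero. These maps commute with the $\partial_\nu$, are transitive in chains of faces, and are restriction on regular functions.

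For $f$ as in (T1) and $g\in\Bbbk[\Lambda_\omega][1/f]$, one computes $c_v(g)$ by expanding $1/f$ as a geometric series about the monomial $z^{m(v)}$. So $c_v(g)$ depends on $v$ only through $m(v)$.

**Exact deformations.** Let $\Omega_\sigma=d\log z_1\wedge\dots\wedge d\log z_n$. The divergence for this form is $\operatorname{div}(z^m\partial_\nu)=\langle\nu,m\rangle z^m$. Let $\mathfrak g_\sigma$ be the span of the fields $z^m\partial_\nu$ with $m\ne0$ and $\langle\nu,m\rangle=0$.

A *standard* deformation of $V(\rho)$ is
$$\operatorname{Spec}A_k[\Lambda_\rho][x,y]/(xy-t^\kappa F_\rho),\qquad F_\rho\in A_k[\Lambda_\rho],\quad F_\rho\equiv f_\rho\bmod t.$$
It is framed by the monomials of $\Lambda_\rho$ together with $x$ on $\sigma^+$ and $y$ on $\sigma^-$. For $\rho\subset\partial B$ the standard deformation is $\operatorname{Spec}A_k[\Lambda_\rho][x]$.

Call a framed deformation *exact* if on each $V(\rho)$ it is obtained from a standard one by composing the framings with automorphisms in $\exp(\mathfrak g_\sigma\otimes tA_k)$. The deformation of order zero is exact.

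**Proposition 4.1.** *An exact deformation of $U$ of order $k-1$ has a pre-lift $s$ with the following properties. It is exact on every $V(\rho)$. For interior $\rho$, the coefficient $\lambda_\rho$ of $t^k$ in $\log(F_\rho/f_\rho)$ satisfies $c_v(\lambda_\rho)=0$ for all vertices $v\in\rho$.*

*Proof.* Exact lifts exist on $V(\rho)$. They stay exact when we add elements of $\mathfrak g_\sigma$ or, by (4), of $\Bbbk[\Lambda_\rho]f_\rho^{-1}d_\rho$. Since $V(\rho)$ is affine, any pre-lift $s$ is therefore given on $V(\rho)$ by an exact lift plus Laurent polynomial fields $\theta^\rho=(\theta^\rho_\sigma)_{\sigma\supset\rho}$. We remove these fields.

*Step 1: comparing volume forms.* Orient the lattice at a vertex $v$. On a standard deformation the forms $\Omega_\sigma$ glue to a log volume form, because $F_\rho$ does not involve $x$ or $y$. The automorphisms in $\exp(\mathfrak g_\sigma\otimes tA_k)$ preserve $\Omega_\sigma$. So in order $k-1$ the $\Omega_\sigma$ define a log volume form on $V(v)\setminus Z$ outside codimension two, and hence on all of it.

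Near $p\in V(v)\setminus Z$, write $s$ as in (5) and lift this form to $s'$. In the framing of $s'$ the lift reads $(1+t^kg_\sigma)\Omega_\sigma$. At $\eta_\rho$ it differs from the standard form by a factor in $1+t^k\mathcal O_X$. Hence, for $X_\rho\ni p$,
$$\operatorname{div}\theta^\rho\equiv(g_\sigma)_{\sigma\supset\rho}+\operatorname{div}\xi^\rho\pmod{\mathcal O_{X,\eta_\rho}}. \tag{6}$$
Here $\operatorname{div}\xi^\rho$ is regular at $p$.

*Step 2: poles of the divergence.* By (6), $\operatorname{div}\theta^\rho_\sigma$ and $g_\sigma$ have the same polar part along $X_\rho$. These polar parts thus glue to a section of $\mathcal O_{T_\sigma}/\mathcal O_{X_\sigma}$ over $X_\sigma\setminus Z'$. Since $H^1(X_\sigma\setminus Z',\mathcal O)=0$, this section comes from a Laurent polynomial. We may omit its constant term, so it is the divergence of a field on $T_\sigma$. Subtract these fields from $s$. Now $\operatorname{div}\theta^\rho_\sigma$ is regular along $T_\rho$, and each $g_\sigma$ is regular at $p$.

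*Step 3: the rest of the divergence.* For interior $\rho$ consider $(\operatorname{div}\theta^\rho_{\sigma^+}-\operatorname{div}\theta^\rho_{\sigma^-})|_{T_\rho}$. By (6) it is regular on $X_\rho\setminus Z$ as well as on $T_\rho$, so it is constant. Divergences have no constant term, so it is zero.

Thus for every $\rho$, $\operatorname{div}\theta^\rho$ is a function on $V(\rho)$ without constant term. It is therefore the divergence of a field in $\mathcal O(V(\rho))\otimes\Lambda^*$. By (3), the class of that field in $\mathcal Q$ lies in $\Bbbk[\Lambda_\rho]f_\rho^{-1}d_\rho$, or is zero if $\rho\subset\partial B$. Absorbing it into the exact lift, we may assume $\operatorname{div}\theta^\rho=0$.

*Step 4: constants.* After absorbing elements of $\mathfrak g_\sigma$, the fields $\theta^\rho_\sigma$ are constant. For $\rho\subset\partial B$ their class in $\mathcal Q$ is zero. For interior $\rho$ it is a global section of $E_\rho$, which we subtract from $s$. Now $s$ is exact on every $V(\rho)$.

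Finally, $c_v(\lambda_\rho)$ depends only on the vertex $m(v)$ of the Newton polytope of $f_\rho$. By (T1) there is $\beta\in\Gamma(X_\rho,\mathcal O(Z_\rho))$ with $\beta(p_v)=c_v(\lambda_\rho)$ for all $v$. By (4), adding $\beta d_\rho$ to $s$ replaces $\lambda_\rho$ by $\lambda_\rho-\beta$. ∎

## 5. The defects vanish

Fix $s$ as in Proposition 4.1 and an interior $\tau$. For $g\in K_\tau$, write $g\sim0$ if $g\in\sum_\nu\partial_\nu K_\tau$.

**Lemma 5.1.** *Let $q\in\mathcal M^{\rm gp}_{X,\eta_\tau}$, with class $\bar q\in\Lambda/\Lambda_\tau$. Then*
$$\langle o_\tau,d\log q\rangle+\sum_{\rho\supset\tau}\langle d_\rho,\bar q\rangle\,c_\tau(\lambda_\rho)\sim0.$$

*Proof.* For $\sigma\supset\tau$, let $L_\sigma$ be $\mathcal O_{X_\sigma,\eta_\tau}$ with all monomials inverted. For a unit $u$ of $L_\sigma\otimes A_k$ with reduction $u_0\in L_\sigma$, put
$$\ell(u)=c_\tau\log(u/u_0)\in(K_\tau/{\sim})\otimes tA_k.$$

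We first show that $\ell$ is invariant under $\exp\chi$ for $\chi\in\mathfrak g_\sigma\otimes tA_k$. Take a generator $z^m\partial_\nu$ of $\mathfrak g_\sigma$, and choose $\nu'$ with $\langle\nu',m\rangle=1$. Then
$$z^m\partial_\nu g=\partial_\nu(z^mg),\qquad z^m\frac{\partial_\nu u}{u}=\partial_{\nu'}\Big(z^m\frac{\partial_\nu u}{u}\Big)-\partial_\nu\Big(z^m\frac{\partial_{\nu'}u}{u}\Big).$$
So $\log(e^\chi u/u)=\sum_{j\ge1}\chi^{j-1}(\chi u/u)/j!$ is a sum of derivatives, as required.

Write $s=s'+e$ near $\eta_\tau$, and lift $q$ to $s'$. In the framing of $s'$, the restriction of $q$ to $T_\sigma$ is a power of $t$ times a unit $u_\sigma$. On $V(\rho)$ the framing of $s$ differs from this one by $\xi^\rho$. So the jump of $\ell$ across $\rho$, computed in the framing of $s$, is
$$\ell(u_{\sigma^+})-\ell(u_{\sigma^-})+t^k\langle e_\rho,d\log q\rangle(\eta_\tau). \tag{7}$$

By invariance, we may compute this jump in the standard framing instead. In the completion at $\eta_\rho$, write
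$$q=t^bx^a\gamma\exp\Big(g_0+\sum_{i>0}(g_ix^i+g_i'y^i)\Big),$$
with $a=\langle d_\rho,\bar q\rangle$, $\gamma\in K_\rho^\times$, $g_i,g_i'\in K_\rho\otimes A_k$ and $g_0\equiv0$ modulo $t$. On $\sigma^+$ substitute $y=t^\kappa F_\rho/x$, and on $\sigma^-$ substitute $x=t^\kappa F_\rho/y$. Then $c_\rho\log(u/u_0)$ equals $g_0$ on $\sigma^+$ and $g_0+a\log(F_\rho/f_\rho)$ on $\sigma^-$.

Hence (7) equals $-\langle d_\rho,\bar q\rangle\,c_\tau\log(F_\rho/f_\rho)$. Sum around $\tau$. The terms $\ell(u_\sigma)$ cancel, and the coefficient of $t^k$ gives the claim. ∎

Fix $\sigma\supset\tau$ and put $N=\Lambda_\sigma^*\otimes\Bbbk$, so that $\Theta(\tau)=K_\tau\otimes N$. Let $N_i\subset N$ be the span of the $d_\rho$ with $\rho\in R_i$. By (3) and (5) on the affine set $T_\tau$,
$$o_\tau=g_0+\sum g_i/f_i,\qquad g_0\in\Bbbk[\Lambda_\tau]\otimes N,\quad g_i\in\Bbbk[\Lambda_\tau]\otimes N_i. \tag{8}$$
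Also, $o_\tau$ is regular off $Z$, so it has no pole along the toric boundary of $X_\tau$.

**Lemma 5.2.** *An expression $o$ of the form (8) with no pole along the toric boundary equals $\nu+\sum\beta_i$, with $\nu\in N$ and $\beta_i\in\Gamma(X_\tau,\mathcal O(Z_i))\otimes N_i$.*

*Proof.* The polar part of $o$ along $Z_i$ is a section of $\mathcal O_{Z_i}(Z_i)\otimes N_i$ over $Z_i\cap T_\tau$. Let $p$ be a generic point of $Z_i\setminus T_\tau$. By (iv), either no other $Z_j$ contains $p$, or exactly one does and $|R_i|=|R_j|=2$. In the second case $N_i$ and $N_j$ are distinct lines.

So there is a projection $\pi:N\to N_i$ killing $N_j$ for every other $Z_j$ through $p$. Near $p$, $\pi(o)$ is a section of $\mathcal O(Z_i)\otimes N_i$ with the given polar part. That polar part is therefore regular in codimension one on $Z_i$. Since $Z_i$ is Cohen–Macaulay, it is regular everywhere. It lifts to some $\beta_i$ because $H^1(X_\tau,\mathcal O)=0$. Then $o-\sum\beta_i$ has no poles and is constant. ∎

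**Lemma 5.3.** *Let $r_0\in\Bbbk[\Lambda_\tau]$ and $r_i\in\Bbbk[\Lambda_\tau][1/f_i]$ satisfy $\sum_{i\ge0}r_i\sim0$. Then $\sum c_v(r_i)=0$, and each $c_v(r_i)$ is independent of the vertex $v\in\tau$.*

*Proof.* Put $d=n-2$. Choose a basis of $\Lambda_\tau$ whose positive orthant contains the tangent cone of $\tau$ at $v$. The constant term on $\Bbbk((z_1))\cdots((z_d))\supset K_\tau$ extends $c_v$ and kills derivatives. This proves the first claim.

For the second, it suffices to compare the two ends $m,m'$ of an edge of $\Xi_i$. By (i), $m'-m$ is primitive. So in suitable coordinates, with $z_1=z^{m'-m}$,
$$z^{-m}f_i\in a+bz_1+(z_2,\dots,z_d)\,\Bbbk[z_1^{\pm1},z_2,\dots,z_d],\qquad ab\ne0.$$
By Hensel's lemma, $f_i$ has a root $z_1=\zeta\in\Bbbk[[z_2,\dots,z_d]]$ with constant term $\zeta_0=-a/b$. For $g\in K_\tau$, let $\operatorname{res}(g)$ be the constant term of
$$\operatorname{Res}_{z_1=\zeta}\,g\,\frac{dz_1}{z_1}\in\Bbbk((z_2))\cdots((z_d)).$$
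This functional kills derivatives. A Laurent polynomial vanishing at $\zeta$ is divisible by the irreducible polynomial $f_i$. So $\operatorname{res}$ also kills $r_j$ for $j\ne i$, and hence $\operatorname{res}(r_i)=0$.

Expand $r_i/z_1$ in powers of $z_1-\zeta$. The coefficients are power series in $z_2,\dots,z_d$, up to a fixed monomial. Now re-expand in $z_2,\dots,z_d$ over $\Bbbk((z_1-\zeta_0))$. The power $(z_1-\zeta)^j$ has residue $1$ at $\zeta_0$ if $j=-1$, and residue $0$ otherwise. Therefore
$$\operatorname{res}(r_i)=\operatorname{Res}_{z_1=\zeta_0}\,\bar r\,\frac{dz_1}{z_1},$$
where $\bar r\in\Bbbk[z_1^{\pm1},(a+bz_1)^{-1}]$ is the constant term of $r_i$ with respect to $z_2,\dots,z_d$. By the residue theorem on $\mathbb P^1$, the constant terms of $\bar r$ at $0$ and at $\infty$ agree. These are the constant terms of $r_i$ at $m$ and at $m'$. ∎

**Proposition 5.4.** *$o_\tau=0$.*

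*Proof.* Write $o_\tau=\nu+\sum\beta_i$ by Lemma 5.2. Lemma 5.1 with $q=z^m$, $m\in\Lambda_\tau$, gives $\langle\nu,m\rangle\sim0$. So $\nu\in\Lambda_\tau^\perp\otimes\Bbbk$ by Lemma 5.3. For general $q$, Lemma 5.1 now says that, in each coordinate,
$$\nu+\sum_i\beta_i+\sum_\rho c_\tau(\lambda_\rho)\,d_\rho\sim0.$$
Here $c_\tau(\lambda_\rho)$ lies in $\Bbbk[\Lambda_\tau][1/f_i]$ if $\rho\in R_i$, and in $\Bbbk[\Lambda_\tau]$ if $\rho$ lies in no block. It is killed by every $c_v$, by Proposition 4.1.

Lemma 5.3 therefore shows that $\beta_i(p_v)$ is independent of $v$, and that $o_\tau(p_v)=0$. By (i) and (T1), $\beta_i$ is determined by its values at the fixed points, so it is constant. Thus $o_\tau$ is constant, and hence zero. ∎

## 6. Proof of Theorem A

By Propositions 4.1 and 5.4, every exact deformation of $U$ has an exact lift. We obtain compatible deformations of all orders.

Restrict them to $X\setminus Z'$. Since $D\cap Z\subset Z'$, the horizontal divisor of the log structure is a flat lift of $D$ there. Push the structure sheaves and the ideals of these divisors forward along $j:X\setminus Z'\to X$. By (T2), $j_*$ recovers $\mathcal O_X$ and $\mathcal I_D$, and $R^1j_*$ vanishes on both. By induction on $k$, we get compatible flat lifts $(X_k,D_k)$ of $(X,D)$. Let $(\hat X,\hat D)$ be their limit.

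On an affine open set disjoint from $Z$, a chart lifts successively to all orders. This gives compatible étale maps to $\operatorname{Spec}\Bbbk[P_\omega]/(t^{k+1})$. So off $Z$ the pair is étale locally the completion of a toric model, and it induces the given log structure.

The divisor $\hat D$ is reduced because it is flat with reduced central fibre. Similarly $\hat X$ is Cohen–Macaulay. Let $\mathfrak p$ be a height one prime in a local ring of $\hat X$. A prime minimal over $\mathfrak p+(t)$ gives a point of codimension at most one in $X$. This point lies outside $Z$, where $\hat X$ is normal. So $\hat X$ is regular at $\mathfrak p$, and it is normal by Serre's criterion. ∎

## 7. Proof of Theorem B

### The pair

Let $\Pi\subset\mathbb R^2$ be the convex polygon with the two cells
$$\tau_+=\operatorname{conv}\{(0,0),(3,0),(2,1),(0,1)\},$$
$$\tau_-=\operatorname{conv}\{(0,0),(3,0),(3,-1),(2,-2),(1,-2),(0,-1)\},$$
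and let $\omega$ be their common edge. Let $z,y,y'$ be the monomials with exponents $(1,0),(0,1),(0,-1)$. Thus $y'=0$ on $X_{\tau_+}$ and $y=0$ on $X_{\tau_-}$. For $j\in\mathbb Z/6$ put
$$F_j=1+z+a_jy+b_jy',$$
where $a_j=0,1$ for $j\equiv0,1\pmod 2$, and $b_j=1,z,0$ for $j\equiv0,1,2\pmod 3$. As polynomials,
$$F_5F_6-F_2F_3=yy'. \tag{9}$$
The normal fans of $\tau_\pm$ refine those of the Newton polygons of the restrictions of $F_j$. So each vertex $u$ of $\Pi$ selects a leading exponent $m_j(u)$ of $F_j$.

Let $H$ be the lattice hexagon with vertices $h_j$ satisfying $h_{j-1}+h_{j+1}=h_j$, divided into six unimodular triangles at $0$. Let $d_j$ be the normals to its rays, so that
$$d_j+d_{j+2}+d_{j+4}=0,\qquad d_j+d_{j+3}=0. \tag{10}$$
For fixed $u$, the exponent $m_j(u)$ depends only on $j$ modulo $2$ or only on $j$ modulo $3$. By (10) there is therefore an integral piecewise linear map $\mu_u:H\to\mathbb R^2$ with kink $-m_j(u)$ along $[0,h_j]$. We normalize all $\mu_u$ to vanish on one fixed triangle.

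Fix an integer $M\gg0$. For cells $\alpha$ of $\Pi$ and $\beta$ of $H$, define the cell $\alpha\times\beta$ of $B\subset\mathbb R^4$ as
$$\operatorname{conv}\{(Mu+\mu_u(h),\,h): u\in\alpha,\ h\in\beta\text{ vertices}\}.$$
For each edge $[u,u']$ of $\Pi$, the values of $\mu_u-\mu_{u'}$ are parallel to that edge. So these lattice polytopes form a complex of combinatorial type $\Pi\times H$. For the same reason, the maps
$$(p,h)\mapsto(p-Mu-\mu_u(h),\ h-h_0)$$
define compatible fan structures at the vertices $(u,h_0)$. The fans are the product fans, which have convex support. Let $\varphi$ be the polarization with all kinks equal to $1$, and take trivial gluing data.

At vertices over $u$, give $\tau_\pm\times[0,h_j]$ the slab function $F_j$ divided by its leading monomial. Give the cells $\omega\times(\text{triangle})$ the slab function $1$. The choice of kinks of $\mu_u$ is exactly the rule for changing vertices. Condition (1) holds at $\tau_\pm\times\{0\}$ by (10), and is immediate at $\omega\times[0,h_j]$. These are all the interior cells of codimension two. So we have a positive, pre-polarized toric log CY-pair.

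The pair is locally rigid. All Newton polytopes are points, unit segments or unimodular triangles. At $\tau_+\times\{0\}$ there are two divisors, each arising three times. At $\tau_-\times\{0\}$ there are three, each arising twice. At every other $\tau$ there is at most one, arising at most twice. This gives (i) and (ii).

For (iii), consider the Minkowski sum at $\tau_\pm\times\{0\}$. Each of its edges, except the one corresponding to $\omega$, comes from a single summand. These edges connect the vertices of each summand, so every function $a_i$ in (iii) is constant.

### The obstruction

Suppose a formal toric degeneration $\hat X$ exists. Consider
$$V=V(\omega\times\{0\})=\operatorname{Spec}\Bbbk[z^{\pm1},y,y',x_1,\dots,x_6]/(yy',\ x_{j-1}x_{j+1},\ x_jx_{j+3}).$$
We claim that modulo $t^2$ the induced deformation of $V$ is
$$yy'=t,\qquad x_{j-1}x_{j+1}=tF_jx_j,\qquad x_jx_{j+3}=0. \tag{11}$$

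Where all $F_j$ are invertible, (1) provides units $\epsilon_j$ with $\epsilon_{j-1}\epsilon_{j+1}/\epsilon_j=F_j$ modulo $t$. In the coordinates $x_j/\epsilon_j$, (11) becomes the toric model modulo $t^2$. So on this dense open set, (11) is the log smooth deformation of our log structure. Flatness of (11) is a set of identities in the reduced ring $\mathcal O(V)$, so it holds on all of $V$.

By (T3), the classes of (11) and of $\hat X$ in $T^1_V$ agree at the generic point of every stratum. The module $T^1_V$ is $\mathbb Z^4$-graded, so its associated primes are among these points. Hence the classes are equal, which proves the claim.

Let $R=\Gamma(V,\mathcal O_{\hat X})$. It is $t$-adically complete and has no $t$-torsion. Lift the coordinates of (11) to $R$, and multiply $y'$ by a unit so that $yy'=t$. Then
$$x_{j-1}x_{j+1}=tG_j,\qquad G_j\equiv F_jx_j\bmod t,\qquad x_1x_4=t^2K$$
for some $G_j,K\in R$. Computing $x_1x_2x_3x_4$ and $x_4x_5x_6x_1$ in two ways gives
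$$x_2x_3K=G_2G_3,\qquad x_5x_6K=G_5G_6. \tag{12}$$

By (9) and (12), $K-F_2F_3$ is killed modulo $t$ by both $x_2x_3$ and $x_5x_6$. So $K-F_2F_3\equiv gx_1+g'x_4$ modulo $t$ for some $g,g'\in R$. Replace $x_1$ by $x_1-t^2g'$ and $x_4$ by $x_4-t^2g$. The relations above keep their form, and now, by (9),
$$K=F_2F_3+tL=F_5F_6+t(L-1)$$
for some $L\in R$. Substituting into (12) and dividing by $t$ gives
$$x_2x_3L\in(F_2,F_3,t),\qquad x_5x_6(L-1)\in(F_5,F_6,t).$$

Set $z=-1$ and $y=y'=0$, so that $t$ and all $F_j$ vanish. Then $L=0$ on the $(x_2,x_3)$-plane and $L=1$ on the $(x_5,x_6)$-plane. These planes meet at the origin, a contradiction. ∎

The example has $D\neq\emptyset$, which [GS11] allows. The obstruction is local, at a point outside $D$. The failure of the conclusion of Lemma 5.2 is visible on $X_{\tau_+}$:
$$\frac zy\Big(\frac1{1+z}-\frac1{1+z+y}\Big)=\frac{z}{(1+z)(1+z+y)}.$$
This function has no pole along the toric boundary and vanishes at every fixed point. By (i) and (iii), it is therefore not a sum of sections of $\mathcal O(Z_1)$ and $\mathcal O(Z_2)$.

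## References

[A] K. Altmann, *The versal deformation of an isolated toric Gorenstein singularity*, Invent. Math. 128 (1997).

[CLM] K. Chan, N. C. Leung, Z. N. Ma, *Geometry of the Maurer–Cartan equation near degenerate Calabi–Yau varieties*, J. Differential Geom. 125 (2023).

[CLS] D. Cox, J. Little, H. Schenck, *Toric Varieties*, AMS, 2011.

[F] S. Felten, *Global Logarithmic Deformation Theory*, Lecture Notes in Math. 2373, 2025.

[FFR] S. Felten, M. Filip, H. Ruddat, *Smoothing toroidal crossing spaces*, Forum Math. Pi 9 (2021).

[FZ] S. Felten, M. Zach, *Log Hodge–de Rham degeneration beyond the toroidal case*, arXiv:2611.19580.

[GHS] M. Gross, P. Hacking, B. Siebert, *Theta functions on varieties with effective anti-canonical class*, Mem. Amer. Math. Soc. 278 (2022).

[GS06] M. Gross, B. Siebert, *Mirror symmetry via logarithmic degeneration data I*, J. Differential Geom. 72 (2006).

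[GS10] M. Gross, B. Siebert, *Mirror symmetry via logarithmic degeneration data II*, J. Algebraic Geom. 19 (2010).

[GS11] M. Gross, B. Siebert, *From real affine geometry to complex geometry*, Ann. of Math. 174 (2011); arXiv:math/0703822.

[H] R. Hartshorne, *Local Cohomology*, Lecture Notes in Math. 41, 1967.

[K] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins, 1989.

[KS] M. Kontsevich, Y. Soibelman, *Affine structures and non-Archimedean analytic spaces*, in The Unity of Mathematics, Birkhäuser, 2006.

[RS] H. Ruddat, B. Siebert, *Period integrals from wall structures via tropical cycles, canonical coordinates in mirror symmetry and analyticity of toric degenerations*, Publ. Math. IHÉS 132 (2020).
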